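\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Sph}{\mathbf{S}^{d-1}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Op}{\mathsf{Op}}
\newcommand{\Ham}{\mathsf{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title[Weak type $(1,1)$ for sub-Riemannian waves]{Weak type $(1,1)$ estimates for sub-Riemannian waves with symplectic characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

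\begin{document}

\begin{abstract}
Let $L$ be a sub-Laplacian on a closed contact (more generally, fat) manifold, or on a M\'etivier group, of dimension $d$. We prove that the wave operator of critical order $(1+t^2L)^{-(d-1)/4}e^{it\sqrt L}$ is of weak type $(1,1)$. On M\'etivier groups it also maps the Folland--Stein Hardy space to $L^1$, uniformly in $t$, which answers a question of M\"uller and Seeger. Both results follow from a factorization of the propagator, obtained from a symplectic reduction near the characteristic set.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The behaviour of waves on $L^1$ is well understood for an elliptic Laplacian in dimension $d$. The operator
$$(1+\Delta)^{-(d-1)/4}e^{it\sqrt\Delta}$$
maps the Hardy space to $L^1$, by the work of Miyachi \cite{Mi} and Peral \cite{Pe} on $\R^d$ and of Seeger, Sogge and Stein \cite{SSS} on closed manifolds. Tao \cite{Tao} later proved, by a different method, that it is of weak type $(1,1)$. For a sub-Laplacian, conjugate points occur at arbitrarily short times and the propagator is not a Fourier integral operator. M\"uller and Stein \cite{MSt} obtained $L^1$ bounds on Heisenberg groups with any loss larger than $(d-1)/2$, and asked what holds on $L^1$ in the limiting case. On groups of Heisenberg type, M\"uller and Seeger \cite{MSe} proved a bound from an isotropic local Hardy space to $L^1$. That space is not invariant under the dilations of the group, and they left open whether some Hardy space, suitable for interpolation, gives a bound uniform in time. Martini and M\"uller \cite{MM} reached every loss larger than $(d-1)/2$ on M\'etivier groups, and no smaller loss is possible for any sub-Laplacian \cite{MMN}. See \cite{MNSS} for recent related work. A weak type estimate was recently proved for an elliptic Laplacian on $ax+b$ groups \cite{WY}. We know of none at the critical order for a non-elliptic sub-Laplacian, even on the three-dimensional Heisenberg group.

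In this paper we prove the analogue of Tao's theorem for all fat structures on closed manifolds and for all M\'etivier groups, and we answer the question of M\"uller and Seeger. The starting point comes from magnetic spectral theory. Following Raymond and V\~u Ng\d{o}c \cite{RV}, Morin \cite{Morin} splits phase space along the zero set of a magnetic Hamiltonian, which is symplectic. The Hamiltonian then becomes a family of harmonic oscillators, up to a cubic remainder. The characteristic set of a fat structure has the same geometry. We use this reduction to follow a wave packet through an unbounded number of cyclotron periods. Only the quadratic step of the normal form is needed, so resonances play no role.

\subsection{Definition of the sub-Laplacian}

Let $M$ be a connected manifold of dimension $d$ with a smooth positive measure. Let $\mathcal D\subset TM$ be a subbundle of rank $n<d$ with a scalar product. We set
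$$k=d-n,\qquad \kappa=\frac{d-1}{2}.$$
If $X_1,\dots,X_n$ is a local orthonormal frame of $\mathcal D$, the sub-Laplacian and its Hamiltonian are
$$L=\sum_{j=1}^n X_j^*X_j,\qquad H=\sum_{j=1}^n h_j^2,\qquad h_j(z,\zeta)=\zeta\cdot X_j(z).$$
The characteristic set is $\Sigma=\{H=0,\ \zeta\ne0\}$. We write $\Ham_f$ for the Hamiltonian field of $f$, $\{f,g\}=\Ham_fg$, and $\dist$ for the sub-Riemannian distance. The class $S^{-\kappa}$ consists of the smooth functions on $[0,\infty)$ with $|m^{(\nu)}(s)|\le C_\nu(1+s)^{-\kappa-\nu}$ for all $\nu$.

\subsection{Assumptions}

The role of the magnetic field is played by the skew-symmetric matrix $\B=(\{h_i,h_j\})_{i,j}$.

\begin{assumption}
The structure is fat: $\B$ is invertible at every point of $\Sigma$.
\end{assumption}

This says that $\Sigma$ is symplectic. For $k=1$ it says that $\mathcal D$ is a contact distribution, with an arbitrary metric. If $v\in\R^n\setminus0$, the map $\zeta\mapsto\B(z,\zeta)v$ embeds the annihilator of $\mathcal D_z$ in $v^\perp$. Hence $k\le n-1$, that is,
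\begin{equation}\label{fat}
n-\frac d2\ge\frac12 .
\end{equation}

\begin{assumption}
Either $M$ is closed, or $M$ is a two-step stratified group with Haar measure and a left-invariant metric on its first layer $\mathcal D$.
\end{assumption}

In the second case $M$ is called a M\'etivier group. In both cases $L$ is essentially self-adjoint and the measure is doubling \cite{NSW}. The heat kernel satisfies $e^{-sL}(y,y)\le C|B(y,\sqrt s)|^{-1}$ \cite{JS,VSC}, and the kernel of $\cos(t\sqrt L)$ is supported in $\{\dist\le|t|\}$ \cite{Me}.

\subsection{Local coordinates}\label{coordinates}

A chart identifies an open subset of $M$ with a Euclidean ball $\U\subset\R^d$ carrying an orthonormal frame. We fix concentric balls $\U_0\Subset\U_1\Subset\U$, and $\chi\in C_c^\infty(\U)$ equal to $1$ near $\overline{\U_1}$. If the measure is $\varrho\,\dd z$, we identify a function $u$ supported in $\U$ with $\varrho^{1/2}u$. Then $L$ has Weyl symbol $H+V(z)$, with $V$ real and smooth.

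Our constants depend on the chart only through the radii, $C^\infty$ bounds for the $X_j$ and $\log\varrho$, a lower bound for $|X_1\wedge\dots\wedge X_n|$, and a bound for $\B^{-1}$ on $\Sigma\cap\{|\zeta|=1\}$. They depend on $m$ only through finitely many seminorms.

We write $\zeta=\lambda\omega$ with $\omega\in\Sph$, and
$$r=r(y,\omega)=H(y,\omega)^{1/2}.$$
After dilating the coordinates we may assume $r\le1$. Since the $X_j$ are independent,
\begin{equation}\label{volume}
|\{\omega\in\Sph:\ r(y,\omega)\le s\}|\lesssim s^n .
\end{equation}

\subsection{Wave packets}

We fix an even $\beta_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set $\beta(s)=(\beta_0(s)-\beta_0(2s))\one_{s>0}$. A \emph{bump at scale} $\Lambda$ is a function $\phi(\lambda)$, supported where $\lambda\approx\Lambda$, with $(\lambda\partial_\lambda)^\nu\phi=O(1)$ for all $\nu$. A \emph{profile} is a function $f(\lambda,x)$, for $\lambda\approx\Lambda$ and $x\in\R^d$, for which the norms
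$$\|f\|_{(K)}=\sup_{\lambda}\sum_{|\alpha|+|\alpha'|+\nu\le K}\|x^\alpha\partial_x^{\alpha'}(\lambda\partial_\lambda)^\nu f\|_{L^2_x}$$
are finite. The wave packet centred at $w=(z_0,\zeta_0)$ is
$$\G_{\lambda,w}f(z)=\chi(z)\,e^{i\lambda\zeta_0\cdot(z-z_0)}f\big(\lambda,\lambda^{1/2}(z-z_0)\big).$$
Fix $f_0\in C_c^\infty(\R^d)$ equal to $1$ near $0$. For a smooth function $\psi(y,\omega)$, we define an operator $B_\psi$ on functions supported in $\U_0$ by its kernel
\begin{equation}\label{defB}
B_\psi\delta_y=(2\pi)^{-d}\iint\psi(y,\omega)\big(1-\beta_0(\lambda)\big)\,\G_{\lambda,(y,\omega)}f_0\ \lambda^{d-1}\,\dd\lambda\,\dd\omega .
\end{equation}
It is a pseudodifferential operator with symbol $\psi$, and $1-B_1$ is smoothing (Lemma \ref{identity}). We use Weyl quantization throughout, and refer to \cite{Zw} for its calculus.

\subsection{Main results}

We begin with the classical flow. The trajectory $w(\sigma)=(z(\sigma),\zeta(\sigma))$ of $H$ issued from $w=(y,\omega)$ projects to a geodesic of speed $2r$. Covering a unit length therefore takes a time of order $1/r$.

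\begin{theorem}\label{classical}
Let $w=(y,\omega)\in\U_0\times\Sph$ with $r>0$.
\begin{enumerate}
\item[(i)] If $r$ is small enough, then $|w(\sigma)-w|\lesssim r$ for $|\sigma|\le1/r$.
\item[(ii)] Suppose that $z(\sigma)\in\U_1$ for $0\le\sigma\le1/r$. On this interval $|\zeta(\sigma)|\approx1$, and the differential of the flow of $H$ at $w$ is $O(1)$.
\item[(iii)] Under the same hypothesis, let $\Phi_t$, $0\le t\le1$, be the flow of $\sqrt H$. Then $\dd\Phi_t(w)$ is the sum of a bounded matrix and of a matrix of rank at most one and norm $O(1/r)$. Each derivative of $\Phi_t$ at $w$ is $O(r^{-C})$, with $C$ depending on its order.
\end{enumerate}
\end{theorem}

From this we deduce a factorization of the propagator. In the sequel
$$T=m(\sqrt L)\,e^{-i\sqrt L}.$$

\begin{theorem}[Factorization]\label{factorization}
Suppose that the hypothesis of Theorem \ref{classical}(ii) holds on $\supp\psi$. Let $\Omega\subset M$ have finite measure, and let $m\in S^{-\kappa}$ have compact support in $[1,\infty)$. Then
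$$\one_\Omega\,TB_\psi=\one_\Omega\sum_{\alpha=1}^{2d}\sum_{l\ge0}S_{l,\alpha}A_{l,\alpha}+E,$$
where
$$\|A_{l,\alpha}\|_{L^1\to L^1}\lesssim2^{-l/2},\qquad\|S_{l,\alpha}\|_{L^1\to L^{1,\infty}}\lesssim1+l,\qquad\|E\|_{L^1\to L^1}\lesssim1 .$$
The constants depend on $|\Omega|$ and on bounds for $\psi$, but not on the support of $m$.
\end{theorem}

Here $A_{l,\alpha}$ averages over the endpoints of the unit geodesics with $r\approx2^{-l}$, and $S_{l,\alpha}$ is a singular integral. We obtain the following two endpoint estimates.

\begin{theorem}[Weak type]\label{weak}
Let $m\in S^{-\kappa}$. For $u\in L^1\cap L^2$ and $s>0$,
$$\big|\big\{|m(|t|\sqrt L)\,e^{it\sqrt L}u|>s\big\}\big|\le\frac Cs\,\|u\|_{L^1}.$$
The constant is uniform for $t$ in bounded intervals if $M$ is closed, and for $t\in\R$ if $M$ is a M\'etivier group.
\end{theorem}

\begin{theorem}[Hardy space]\label{hardy}
Let $M$ be a M\'etivier group, $H^1$ its Folland--Stein Hardy space \cite{FS}, and $m\in S^{-\kappa}$. Then
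$$\sup_{t\ne0}\|m(|t|\sqrt L)\,e^{it\sqrt L}\|_{H^1\to L^1}<\infty .$$
\end{theorem}

The space $H^1$ is dilation invariant and interpolates with $L^2$, as required in \cite[\S1.2]{MSe}.

The order $\kappa$ is optimal. Suppose that Theorem \ref{weak} held for $S^{-\kappa'}$. Marcinkiewicz interpolation would then bound $\beta(t\sqrt L/R)\cos(t\sqrt L)$ on $L^p$, $1<p<2$, by $CR^{2\kappa'(1/p-1/2)}$, uniformly for small $t>0$. By \cite[Theorem 1.1(ii)]{MMN} this forces $2\kappa'\ge d-1$.

\subsection{Organization and strategy}

Theorem \ref{classical} is proved in section \ref{secflow}. We then distinguish three ranges of frequencies, with
$$\eps_0=\frac1{16d}.$$
Section \ref{secpackets} treats $r\ge\lambda^{-1/2+\eps_0}$. There each direction $\omega$ and each dyadic scale contribute $O(r^{-d/2})$ to the $L^1$ norm, and this is integrable in $\omega$ by \eqref{fat}. Section \ref{secmicro} treats $r\le\lambda^{-1/2+\eps_0}$, where the wave hardly moves. In section \ref{secaverage} we take $\lambda$ larger than a fixed power of $1/r$, compare the propagator with an averaging operator, and prove Theorem \ref{factorization}. Section \ref{secproofs} contains the proof of Theorem \ref{weak} for groups and for short times, and that of Theorem \ref{hardy}. Large times on closed manifolds are handled in section \ref{seclarge}.

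Several tools are borrowed. The subordination to the Schr\"odinger group is from \cite{MSe}, and a splitting like that between our first two ranges appears in \cite{MM}. The expansion of wave packets is that of Hagedorn \cite{Ha} and Combescure and Robert \cite{CR}. The factorization through an averaging operator is Tao's idea \cite{Tao}. We replace his treatment of caustics by a choice of very narrow Gaussians, a freedom familiar from the Herman--Kluk formula \cite{HK}.

\section{\textbf{Reduction of the geodesic flow}}\label{secflow}

\subsection{The guiding centre}

The first lemma provides the slow variables of \cite[Theorem 1.1]{Morin} to first order.

\begin{lemma}\label{centre}
Let $\mathcal W=\{z\in\U,\ \frac1{10}<|\zeta|<10,\ H<r_0^2\}$, with $r_0$ small. There is a map $\Gamma=(\Gamma_z,\Gamma_\zeta):\mathcal W\to\R^{2d}$ such that
$$\Gamma(w)=w-\sum_jc_jh_j,\qquad\{H,\Gamma\}=\sum_{i,j}c_{ij}h_ih_j,$$
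with coefficients bounded in $C^\infty$.
\end{lemma}

\begin{proof}
The matrix $\B$ is invertible on $\mathcal W$. Define the $\R^{2d}$-valued functions $c_j$ by $\sum_j\B_{ij}c_j=\{h_i,w\}$. Then $\{h_i,\Gamma\}=-\sum_j\{h_i,c_j\}h_j$, and $\{H,\Gamma\}=2\sum_ih_i\{h_i,\Gamma\}$.
\end{proof}

\subsection{Proof of Theorem \ref{classical}}

Along the trajectory $H=r^2$. As long as it stays in $\mathcal W$, Lemma \ref{centre} gives $|w(\sigma)-w|\lesssim r+r^2|\sigma|$. For small $r$ it therefore cannot leave $\mathcal W$ while $|\sigma|\le1/r$. This proves (i).

In (ii), the inequality $|\dot\zeta|\lesssim r|\zeta|$ gives $|\zeta|\approx1$. If $r$ is bounded below, the time is bounded and Gronwall's lemma concludes. Otherwise choose $w_*\in\Sigma$ at distance $O(r)$ from $w$. By (i) the linearized equation is
$$\dot v=(\mathcal A+O(r))v,\qquad\mathcal Av=2\sum_j\dd h_j(v)\,\Ham_{h_j}\quad\text{at }w_* .$$
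As in \cite[Lemmas 2.1 and 2.2]{Morin}, we split the tangent space at $w_*$ as
$$T\Sigma\oplus T\Sigma^\perp=\bigcap_j\ker\dd h_j\ \oplus\ \operatorname{span}(\Ham_{h_1},\dots,\Ham_{h_n}).$$
The projections are bounded because $\B^{-1}$ is. The map $\mathcal A$ vanishes on $T\Sigma$. On $T\Sigma^\perp$ we have $\mathcal A\Ham_{h_i}=2\sum_j\B_{ij}\Ham_{h_j}$, and $\B$ is skew-symmetric. So $e^{\sigma\mathcal A}$ is bounded uniformly in $\sigma\in\R$. Duhamel's formula and Gronwall's lemma give $|v(\sigma)|\lesssim e^{Cr\sigma}|v(0)|$, which proves (ii).

Finally $\Phi_t(w)=w(t/(2\sqrt{H(w)}))$. Its differential is that of the flow of $H$, plus the term $\Ham_H\otimes\dd(t/(2\sqrt H))$, whose norm is $O(r\cdot r^{-2})$. The higher derivatives of the flow of $H$ solve inhomogeneous linearized equations. By (ii) and induction they grow polynomially in $\sigma$. This proves (iii).\qed

\section{\textbf{Propagation of wave packets}}\label{secpackets}

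In this section $w=(y,\omega)$ satisfies the hypothesis of Theorem \ref{classical}(ii), and
$$\lambda\approx\Lambda,\qquad r\ge\Lambda^{-1/2+\eps_0},\qquad R=\lambda r,\qquad\vartheta=\frac1{\Lambda^{1/2}r}\le\Lambda^{-\eps_0}.$$
We write $u\equiv v$ if $\|u-v\|_{L^2}\lesssim\Lambda^{-N}$, where $N$ is as large as we wish provided the expansions are truncated far enough. All estimates are linear in the initial profile $f$ and involve one norm $\|f\|_{(K)}$. In the end a fixed $N$, depending only on $d$, will suffice.

\subsection{The action of $L$ on a packet}

Let $q_\nu(x,\xi)$ be the Taylor term of degree $\nu$ of $H$ at $w$, plus the Taylor term of degree $\nu-4$ of $V$. Translating and rescaling the Weyl symbol gives
\begin{equation}\label{taylor}
L\,\G_{\lambda,w}f\equiv\lambda^2\,\G_{\lambda,w}\sum_{\nu\ge0}\lambda^{-\nu/2}\Op(q_\nu)f .
\end{equation}
This expansion holds in every Sobolev norm, so it can be iterated. Here $q_0=r^2$, and the coefficients of $q_1$ are $O(r)$. Consequently
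\begin{equation}\label{energy}
(L-R^2)\,\G_{\lambda,w}f\equiv R^2\vartheta\,\G_{\lambda,w}f',
\end{equation}
with a new bounded profile $f'$. Iterating and using the spectral theorem, we get
\begin{equation}\label{spectral}
F(L/R^2)\,\G_{\lambda,w}f\equiv0\quad\text{if $F$ is bounded and vanishes near $1$}.
\end{equation}
The same formulas hold at every point $w(\sigma)$.

We shall also use that, for a bump $\phi$ at scale $\Lambda$, $|\zeta_0|\approx1$ and $c\in\R$,
\begin{equation}\label{plate}
\Big\|\int\phi(\lambda)\lambda^\kappa e^{ic\lambda}\,\G_{\lambda,(z_0,\zeta_0)}f\,\dd\lambda\Big\|_{L^1}\lesssim\|f\|_{(K)} .
\end{equation}
Indeed, integration by parts in $\lambda$ bounds the function by
$$\Lambda^{\kappa+1}\big\langle\Lambda(\zeta_0\cdot(z-z_0)+c)\big\rangle^{-2}\big\langle\Lambda^{1/2}(z-z_0)\big\rangle^{-d}\,\|f\|_{(K)} .$$

\subsection{The Schr\"odinger group}

\begin{lemma}\label{schrodinger}
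For $0\le\tau\le1$ and a bounded profile $f$,
$$e^{-i\tau L/R}\,\G_{\lambda,w}f\equiv e^{iR\tau}\,\G_{\lambda,w(\tau/r)}f^\tau,$$
with uniformly bounded profiles $f^\tau$.
\end{lemma}

\begin{proof}
Put $\sigma=\tau/r$. We look for a solution of $i\partial_\sigma u=\lambda^{-1}Lu$ of the form $e^{i\lambda r^2\sigma}\G_{\lambda,w(\sigma)}f(\sigma)$. By Hamilton's equations and the identity $\zeta\cdot\dot z=2r^2$, the terms $\nu=0,1$ of \eqref{taylor} cancel. What remains is
$$i\partial_\sigma f=\sum_{\nu\ge2}\lambda^{1-\nu/2}\Op(q_\nu(\sigma))f .$$
Let $U(\sigma,\sigma')$ be the unitary propagator of $\Op(q_2(\sigma))$. It conjugates $(x,D_x)$ by the linearized flow, which is bounded by Theorem \ref{classical}(ii). So $U(\sigma,\sigma')$ is uniformly bounded on the Schwartz space.

Take $f(\sigma)=\sum_{\nu<N'}\lambda^{-\nu/2}f^{(\nu)}(\sigma)$, with $f^{(0)}=U(\sigma,0)f$ and
$$f^{(\nu)}(\sigma)=-i\int_0^\sigma U(\sigma,\sigma')\sum_{p=1}^\nu\Op(q_{p+2}(\sigma'))f^{(\nu-p)}(\sigma')\,\dd\sigma' .$$
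By induction $f^{(\nu)}=O(r^{-\nu})$ in every norm. Thus $f(\sigma)$ is bounded, and the equation holds up to $O(\vartheta^{N'-1})$. Duhamel's formula on a time interval of length at most $\Lambda^{1/2}$ finishes the proof.
\end{proof}

\subsection{The contribution of one direction}

\begin{proposition}\label{direction}
For a bump $\phi$ at scale $\Lambda$,
$$\Big\|T\int\phi(\lambda)\,\G_{\lambda,w}f\ \lambda^{d-1}\dd\lambda\Big\|_{L^1(\Omega)}\lesssim r^{-d/2}\,\|f\|_{(K)} .$$
\end{proposition}

\begin{proof}
Let $\chi_0\in C_c^\infty((\frac12,2))$ equal $1$ near $1$. By \eqref{spectral} we may insert $\chi_0(L/R^2)$. Fourier inversion gives
$$m(R\sqrt p)\chi_0(p)e^{-iR\sqrt p}=\int k_R(\tau)e^{-iR\tau p}\,\dd\tau,$$
where
$$k_R(\tau)=\frac R{2\pi}\int e^{iR(\tau p-\sqrt p)}m(R\sqrt p)\chi_0(p)\,\dd p .$$
The phase has a non-degenerate critical point at $p=1/(4\tau^2)$. By stationary phase \cite[\S1.1]{So},
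$$k_R(\tau)=R^{1/2}e^{-iR/(4\tau)}b(R,\tau)+O\big((R\langle\tau\rangle)^{-\infty}\big),$$
where $b$ is supported in $\frac14<\tau<1$ and $(R\partial_R)^\nu\partial_\tau^{\nu'}b=O(R^{-\kappa})$. With $\varphi(\tau)=\tau+1/(4\tau)$ we obtain
$$T\G_{\lambda,w}f\equiv R^{1/2}\int e^{-iR\varphi(\tau)}\,b(R,\tau)\,e^{-i\tau(L-R^2)/R}\,\G_{\lambda,w}f\,\dd\tau .$$

We integrate by parts twice with the operator
$$(1+i\varphi'/\vartheta)^{-1}\big(1-(R\vartheta)^{-1}\partial_\tau\big),$$
which leaves $e^{-iR\varphi}$ unchanged. When $(R\vartheta)^{-1}\partial_\tau$ falls on the group, \eqref{energy} replaces $f$ by another bounded profile. When it falls on $(1+i\varphi'/\vartheta)^{-1}$, it costs a factor $(R\vartheta^2)^{-1}\approx r\le1$. Moreover $|\varphi'|\approx|\tau-\frac12|$.

By Lemma \ref{schrodinger}, $T\G_{\lambda,w}f$ is therefore, up to a negligible error, a finite sum of terms
$$R^{1/2}\int\tilde b(R,\tau)\,e^{iR(\tau-1/(4\tau))}\,\G_{\lambda,w(\tau/r)}\tilde f^\tau\,\dd\tau .$$
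The profiles $\tilde f^\tau$ are bounded, and
$$(R\partial_R)^\nu\tilde b=O\big(R^{-\kappa}\langle(\tau-\tfrac12)/\vartheta\rangle^{-2}\big).$$
We apply \eqref{plate} for each $\tau$, using $d-1=2\kappa$, and then integrate in $\tau$. The result is
$$r^{-\kappa}(\Lambda r)^{1/2}\vartheta=r^{-d/2}.$$
Errors that are negligible in $L^2$ are negligible in $L^1(\Omega)$.
\end{proof}

\subsection{The leading term}

When powers of $1/r$ may be lost, we can identify the leading term. Suppose that $R\approx2^p$, and set
\begin{equation}\label{defmu}
\mu_p(s)=s^\kappa m(s)\tilde\beta(2^{-p}s).
\end{equation}
Here $\tilde\beta\in C_c^\infty((0,\infty))$ is a fixed function, equal to $1$ near all the possible values of $2^{-p}R$. The functions $\mu_p(2^p\,\cdot)$ are bounded in $C_c^\infty$.

Let $U_w$ be the time-one propagator of the Weyl quantization of the quadratic Taylor term of $\sqrt H$ along $\Phi_t(w)$. It is a metaplectic operator associated with $\dd\Phi_1(w)$, and it depends continuously on $w$.

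\begin{lemma}\label{leading}
For all $K$ and $N$ there are $C$ and $K'$ such that
$$T\G_{\lambda,w}f=R^{-\kappa}\mu_p(\sqrt L)\,\G_{\lambda,\Phi_1(w)}\big(U_wf+\lambda^{-1/2}f'\big)+O_{L^2}\big(r^{-C}\Lambda^{-N}\|f\|_{(K')}\big),$$
with $\|f'\|_{(K)}\lesssim r^{-C}\|f\|_{(K')}$.
\end{lemma}

\begin{proof}
For $s\ge0$, the Taylor polynomial of $\sqrt s$ at $1$ of degree $N'-1$ has error $O(|s-1|^{N'})$. Put $s=L/R^2$ and use \eqref{taylor} and \eqref{energy}. At each point $\tilde w=\Phi_t(w)$ we get
$$\sqrt L\,\G_{\lambda,\tilde w}f\equiv\lambda\,\G_{\lambda,\tilde w}\sum_\nu\lambda^{-\nu/2}\Op(\tilde q_\nu)f,$$
where the $\tilde q_\nu$ are polynomials with coefficients $O(r^{-C_\nu})$. The first three are
$$r,\qquad\frac{q_1}{2r},\qquad\frac{q_2}{2r}-\frac{q_1^2}{8r^3},$$
which are the Taylor terms of $\sqrt H$.

Now repeat the proof of Lemma \ref{schrodinger} for the equation $i\partial_tu=\sqrt Lu$, with $u=\G_{\lambda,\Phi_t(w)}f(t)$. No phase factor appears, since $\zeta\cdot\dot z=\sqrt H$. By Theorem \ref{classical}(iii), the quadratic propagators multiply each Schwartz seminorm by at most a power of $1/r$. This expands $e^{-i\sqrt L}\G_{\lambda,w}f$, with leading profile $U_wf$.

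Finally, \eqref{spectral} allows us to replace $m(\sqrt L)$ by $\mu_p(\sqrt L)L^{-\kappa/2}$. On the support of $\mu_p$ we expand $(L/R^2)^{-\kappa/2}$ at $1$ in the same way. The terms after the first contribute to $f'$.
\end{proof}

\section{\textbf{Microlocalization near the characteristic set}}\label{secmicro}

The expansions above fail when $r\approx\lambda^{-1/2}$. In that range it is enough to know that the wave stays near its starting point.

\begin{proposition}\label{near}
Let $y\in\U_0$ and $\Lambda\ge1$. Let $b(\omega,\lambda)$ be a bounded measurable function supported in $\{\Lambda/2\le\lambda\le2\Lambda,\ r\le\Lambda^{-1/2+\eps_0}\}$, and set
$$v=\iint b\ \G_{\lambda,(y,\omega)}f_0\ \lambda^{d-1}\dd\lambda\,\dd\omega .$$
Then $\|Tv\|_{L^1(\Omega)}\lesssim\Lambda^{-1/8}$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ is large. Put
$$\hbar=1/\Lambda,\qquad\rho_1=\hbar^{1/2-3\eps_0},\qquad\rho_2=\hbar^{1/2-\eps_0}.$$
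Apart from the factor $\chi$ and a phase, the Fourier transform of $v$ is
$$\int b\,|\zeta|^{-d/2}\hat f_0\big(|\zeta|^{-1/2}(\,\cdot-\zeta)\big)\,\dd\zeta .$$
Schur's test and \eqref{volume} give
\begin{equation}\label{normv}
\|v\|_{L^2}^2\lesssim\Lambda^d\rho_2^n .
\end{equation}

\emph{Step 1: cutoffs.} As in \cite[Lemma 6.1]{Morin}, we iterate a commutator estimate along nested cutoffs. For finitely many $\nu\ge0$, define on $\mathcal W$
$$a_\nu=\chi'_\nu\big(|\Gamma_z-y|/\rho_1\big)\ \chi'_\nu\big(\sqrt H/\rho_2\big)\ \chi''_\nu\big(|\Gamma_\zeta|\big).$$
Here $\chi'_\nu$ equals $1$ on $[-C,C]$ and is supported in $[-2C,2C]$, while $\chi''_\nu$ equals $1$ on $[\frac14,4]$ and is supported in $[\frac18,8]$. Each cutoff equals $1$ near the support of the previous one.

The $a_\nu$ are compactly supported in $\mathcal W$, and bounded in the class $S_{1/2-\eps_0}$ of \cite[\S4.4]{Zw}. Let $Q_\nu=\chi\,\Op_\hbar(a_\nu)\,\chi$. For $C$ large, $a_\nu=1$ within distance $\rho_2$ of the centres of the packets forming $v$. Hence $(1-Q_\nu)v=O(\hbar^\infty)$.

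By Lemma \ref{centre},
$$\{H,a_\nu\}=O(\rho_2^2/\rho_1)=O(\hbar^{1/2+\eps_0})$$
in that class. The remaining terms in the symbol of $[\hbar^2L,Q_\nu]$ are $O(\hbar^3\rho_2^{-3}+\hbar^2)$. Thus, modulo $O(\hbar^\infty)$,
$$[L,Q_\nu]=\hbar^{-1/2+\eps_0}\,\chi\,\Op_\hbar(c_\nu)\,\chi,$$
with $c_\nu$ bounded in $S_{1/2-\eps_0}$ and supported in $\supp\dd a_\nu$. These symbols live where $|\zeta|\approx1$. So Lemma \ref{subelliptic} and duality give
\begin{equation}\label{gain}
\|(1+L)^{-1/2}Q_\nu\|\lesssim\hbar^{1/2},\qquad\|(1+L)^{-1/2}[L,Q_\nu]\|\lesssim\hbar^{\eps_0}.
\end{equation}

\emph{Step 2: confinement.} Let $u=\cos(t\sqrt L)v$ and $u_\nu=(1-Q_\nu)u$. Since $[L,Q_\nu]Q_{\nu-1}=O(\hbar^\infty)$,
$$(\partial_t^2+L)u_\nu=-[L,Q_\nu]u_{\nu-1}+O(\hbar^\infty),$$
and the Cauchy data of $u_\nu$ are $O(\hbar^\infty)$. We have $|s^{-1}\sin(ts)|\lesssim\langle t\rangle\langle s\rangle^{-1}$. Duhamel's formula, \eqref{gain} and induction give
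$$\|u_\nu(t)\|_{L^2}\lesssim\langle t\rangle^{2\nu}\hbar^{\nu\eps_0}\Lambda^{d/2}.$$
Let $F$ be even, with $\langle t\rangle^K\hat F\in L^1$ for all $K$. Writing $F(\sqrt L)$ as an integral of cosines, we get, for $\nu$ large,
\begin{equation}\label{confined}
F(\sqrt L)v=Q_\nu F(\sqrt L)v+O_{L^2}(\hbar^N).
\end{equation}
This applies to $F(s)=m(|s|)e^{-i|s|}$, because $\hat F$ is in $L^2$ and decays rapidly away from $\pm1$. So $Tv$ is negligible outside a Euclidean ball of radius $O(\rho_1)$.

\emph{Step 3: size.} Formula \eqref{confined} also applies to $F(s)=\langle s\rangle^{-p}$ for $p\ge0$. With \eqref{gain} it yields
$$\|(1+L)^{-(p+1)/2}v\|_{L^2}\lesssim\hbar^{1/2}\|(1+L)^{-p/2}v\|_{L^2}+\hbar^N .$$
Induction on the integer $p$, interpolation and \eqref{normv} give $\|Tv\|_{L^2}\lesssim\hbar^{\kappa/2}\Lambda^{d/2}\rho_2^{n/2}$. By the Cauchy--Schwarz inequality,
$$\|Tv\|_{L^1(\Omega)}\lesssim\rho_1^{d/2}\,\hbar^{\kappa/2}\Lambda^{d/2}\rho_2^{n/2}=\Lambda^{(1-n)/4+(3d+n)\eps_0/2}\le\Lambda^{-1/8},$$
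since $n\ge2$.
\end{proof}

\section{\textbf{Comparison with an averaging operator}}\label{secaverage}

\subsection{Definition of the operators}

Write $\Phi_1(y,\omega)=(Z,\Xi)$. Let $e_\alpha$, $1\le\alpha\le2d$, be the coordinate vectors and their opposites. Choose a smooth partition of unity $(\theta_\alpha)$ on $\Sph$ with $\omega\cdot e_\alpha\ge1/(2\sqrt d)$ on $\supp\theta_\alpha$. For $l\ge0$ set
$$\psi_{l,\alpha}=\psi\,\beta(2^lr)\,\theta_\alpha(\Xi/|\Xi|),\qquad\gamma=\Xi\cdot e_\alpha .$$
On $\supp\psi_{l,\alpha}$ we have $r\approx2^{-l}$ and $\gamma\approx1$.

Let $C_0\ge4$ be a large integer, to be chosen below. For
$$j\ge j_l:=C_0(l+1),$$
we define $B_{j,l,\alpha}$ by \eqref{defB}, with $\psi(1-\beta_0(\lambda))$ replaced by $\psi_{l,\alpha}\,\beta(2^{-j}\gamma\lambda)$.

We now fix $\alpha$ and omit it. After an orthogonal change of coordinates $e_\alpha=e_1$, and we write $z=(z_1,z')$. Let $J=\det\partial_\omega Z'$, computed in a positive orthonormal frame of $T_\omega\Sph$. Since $\Phi_1$ is homogeneous, it preserves the Liouville form. Together with Theorem \ref{classical}(iii), this gives
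\begin{equation}\label{gauss}
\Xi\cdot\partial_\zeta Z=0,\qquad|J|\lesssim1/r .
\end{equation}

We want to choose the initial profile so that the final one is
$$F_\eps(x)=\exp\Big(-\frac{\gamma|x'|^2}{2\eps}-\frac{(\Xi\cdot x)^2}2\Big),\qquad0<\eps\le1 .$$

\begin{lemma}\label{gaussian}
There is a Gaussian $g_\eps$, depending on $w$, such that
$$g_\eps(0)=1,\qquad U_wg_\eps=\eps^{-\kappa}c_\eps F_\eps,\qquad c_\eps\in\mathbf C .$$
Each Schwartz seminorm of $g_\eps$ and of $\partial_\omega g_\eps$ is $O((r\eps)^{-C})$. Moreover
$$|c_\eps-c_0|\lesssim r^{-C}\eps^{1/2},$$
where $c_0$ is a continuous function of $w$ with $c_0^2=(-i)^{d-1}\gamma^dJ$.
\end{lemma}

\begin{proof}
Write $F_\eps=e^{-x\cdot\mathsf Gx/2}$, so that $1\lesssim\mathsf G\lesssim1/\eps$. Write
$$\dd\Phi_1=\begin{pmatrix}\mathsf a&\mathsf b\\\mathsf c&\mathsf d\end{pmatrix},\qquad\mathsf Q=\mathsf d^T-i\mathsf b^T\mathsf G,\qquad\mathsf P=-\mathsf c^T+i\mathsf a^T\mathsf G .$$
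The formula for the action of a metaplectic operator on a Gaussian \cite[Chapter 3]{CR} reads
$$U_w^{-1}F_\eps=(\det\mathsf Q)^{-1/2}g_\eps,\qquad g_\eps=e^{ix\cdot\mathsf{PQ}^{-1}x/2},$$
with a continuous choice of the square root.

Since $\dd\Phi_1$ is symplectic, $\mathsf Q^*\mathsf P-\mathsf P^*\mathsf Q=2i\mathsf G$. Hence $\|\mathsf Q^{-1}\|\lesssim\|\mathsf P\|$ and $\operatorname{Im}(\mathsf{PQ}^{-1})=(\mathsf Q^{-1})^*\mathsf G\mathsf Q^{-1}$. With Theorem \ref{classical}(iii), this gives the bounds on $g_\eps$.

By \eqref{gauss}, the first row of $\mathsf{Gb}$ vanishes, and its other rows are those of $\gamma\eps^{-1}\partial_\zeta Z'$. Therefore
$$c_\eps^2=\eps^{d-1}\det(\mathsf d-i\mathsf{Gb})=\det\begin{pmatrix}\partial_\zeta\Xi_1\\\eps\,\partial_\zeta\Xi'-i\gamma\,\partial_\zeta Z'\end{pmatrix}.$$
This is a polynomial in $\eps$ with coefficients $O(r^{-C})$. The radial derivatives of $\Xi_1$ and $Z'$ are $\gamma$ and $0$, so its value at $\eps=0$ is $\gamma(-i\gamma)^{d-1}J$.

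A continuous square root of a Lipschitz function on an interval is H\"older of exponent $\frac12$. So $c_\eps$ converges at the stated rate. The convergence is locally uniform in $w$, and the limit is continuous.
\end{proof}

We can now define
$$c=(2\pi)^{-\kappa}r^{-\kappa}\gamma^{-\kappa-1}c_0,\qquad A_l\delta_y=\int\psi_l\,c\ \delta_{Z(y,\omega)}\,\dd\omega .$$
The map $(y,\omega)\mapsto Z$ is a submersion, so $A_l$ sends integrable functions to integrable functions. By \eqref{gauss}, $|c|\lesssim r^{-d/2}$. By \eqref{volume} and \eqref{fat},
\begin{equation}\label{normA}
\|A_l\|_{L^1\to L^1}\lesssim2^{-l(n-d/2)}\le2^{-l/2}.
\end{equation}
With $\mu_p$ as in \eqref{defmu} and a large constant $C_1$, we also set
$$\Pi_j=\beta(2^{-j}D_1)\,\beta_0(2^{-j}|D|/C_1),\qquad S_{j,l}=\mu_{j-l}(\sqrt L)\,\chi\,\Pi_j,\qquad S_l=\sum_{j\ge j_l}S_{j,l}.$$

\subsection{The comparison}

\begin{proposition}\label{comparison}
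There are $C_0$ and $\delta>0$ such that, for $j\ge j_l$,
$$\|\one_\Omega(TB_{j,l}-S_{j,l}A_l)\|_{L^1\to L^1}\lesssim2^{-\delta j}.$$
\end{proposition}

\begin{proof}
It suffices to apply both operators to $\delta_y$. Let $\Lambda=2^j$ and $\Lambda^{-1/2}\le\eps\le1$. The exponents $C$ below depend only on $d$.

\emph{Step 1: change of profile.} Since $f_0(0)=g_\eps(0)$, we can write $f_0-g_\eps=\sum_px_pg_{\eps,p}$, where the $g_{\eps,p}$ satisfy the same bounds as $g_\eps$. In the integral defining $B_{j,l}\delta_y$, the factor $x_p$ becomes $\lambda^{1/2}(z-y)_p$. We remove it by one integration by parts in $\zeta_p$.

The result is an integral of the same form, with profiles of size $\Lambda^{-1/2}(r\eps)^{-C}$. By Proposition \ref{direction}, replacing $f_0$ by $g_\eps$ changes $TB_{j,l}\delta_y$ by $O(\Lambda^{-1/2}(r\eps)^{-C})$ in $L^1(\Omega)$.

\emph{Step 2: propagation.} We apply Lemmas \ref{leading} and \ref{gaussian}. By \eqref{plate} and Lemma \ref{kernel}, up to an error of the same size, $TB_{j,l}\delta_y$ equals $\mu_{j-l}(\sqrt L)\chi u$, where
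$$u(z)=(2\pi)^{-d}\iint\psi_l\,(r\eps)^{-\kappa}c_\eps\,\beta(\gamma\lambda/\Lambda)\,\lambda^\kappa e^{i\lambda\Xi\cdot(z-Z)}F_\eps\big(\lambda^{1/2}(z-Z)\big)\,\dd\lambda\,\dd\omega .$$
For $C_1$ large, $u-\beta_0(|D|/(C_1\Lambda))u$ is negligible in $L^2$. So it remains to compare $u$ with $\beta(D_1/\Lambda)A_l\delta_y$ in total variation norm.

We first drop the factor $e^{-\lambda(\Xi\cdot(z-Z))^2/2}$ from $F_\eps$. Its difference with $1$ is $O(\Lambda|\Xi\cdot(z-Z)|^2)$, together with its derivatives $(\lambda\partial_\lambda)^\nu$. Integrating by parts in $\lambda$ as for \eqref{plate}, we find an error $O(r^{-C}\Lambda^{-1})$.

We then substitute $\gamma\lambda=\Lambda v$ and $z=Z+se_1+\eta\,\mathbf t(x')$, where
$$\eta=(\eps/\Lambda)^{1/2},\qquad\mathbf t(x')=(-\Xi'\cdot x'/\gamma,\ x').$$
Note that $\Xi\cdot\mathbf t(x')=0$. Replacing $c_\eps$ by $c_0$, at a cost $O(r^{-C}\eps^{1/2})$, we arrive at
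\begin{equation}\label{superposition}
\int_{\R^{d-1}}\Psi_\Lambda(\cdot,x')*_1\mathcal M_{\eta x'}\,\dd x',\qquad\mathcal M_{x'}=\int\psi_l\,c\ \delta_{Z+\mathbf t(x')}\,\dd\omega .
\end{equation}
Here $*_1$ is convolution in the first variable, $\Psi_\Lambda(s,x')=\Lambda\Psi(\Lambda s,x')$, and
$$\Psi(s,x')=(2\pi)^{-\kappa-1}\int\beta(v)\,v^\kappa e^{ivs-v|x'|^2/2}\,\dd v$$
is a Schwartz function. The integral of $\Psi_\Lambda$ in $x'$ is the kernel of $\beta(D_1/\Lambda)$, and $\mathcal M_0=A_l\delta_y$. Thus we have to replace $\mathcal M_{\eta x'}$ by $\mathcal M_0$ in \eqref{superposition}.

\emph{Step 3: sliding along the wave front.} We split
$$\psi_lc=c^\flat+c^\sharp,\qquad c^\flat=\psi_lc\ \beta_0(\eps^{-2/5}J).$$
Since $|c|\lesssim r^{-C}|J|^{1/2}$, the part $c^\flat$ contributes $O(r^{-C}\eps^{1/5})$ to both measures. This disposes of the caustics.

On $\supp c^\sharp$ we have $|J|\ge\eps^{2/5}$, and $c^\sharp$ is smooth in $\omega$. Fix $x'$, and let $Y$ be the vector field on this part of $\Sph$ such that $YZ'=x'$. By \eqref{gauss}, $YZ=\mathbf t$, where $\mathbf t=\mathbf t(x')$. The vector $Y\mathbf t$ is parallel to $e_1$, and Cramer's rule gives
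$$|\operatorname{div}(c^\sharp Y)|+|c^\sharp\,Y\mathbf t|\lesssim r^{-C}\eps^{-4/5}\langle x'\rangle^2 .$$
For a smooth test function $h$,
$$\frac{\dd}{\dd s}\int c^\sharp\,h(Z+s\mathbf t)\,\dd\omega=\int c^\sharp\Big(Y\big[h(Z+s\mathbf t)\big]-s\,(Y\mathbf t)_1\,\partial_1h(Z+s\mathbf t)\Big)\dd\omega .$$
We integrate the first term by parts on the sphere, and then integrate over $0\le s\le\eta$. Denoting by $\mathcal M^\sharp$ the measures built from $c^\sharp$, we get
$$|\langle\mathcal M^\sharp_{\eta x'}-\mathcal M^\sharp_0,h\rangle|\lesssim r^{-C}\eps^{-4/5}\langle x'\rangle^2\big(\eta\|h\|_\infty+\eta^2\|\partial_1h\|_\infty\big).$$
Take $h=\Psi_\Lambda(-\,\cdot,x')*_1h_0$ with $\|h_0\|_\infty\le1$. Then $\|h\|_\infty+\Lambda^{-1}\|\partial_1h\|_\infty$ decays rapidly in $x'$. Since $\eta\le\eps=\eta^2\Lambda$, integration in $x'$ gives an error $O(r^{-C}\eps^{1/5})$.

\emph{Step 4: choice of parameters.} The total error is
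$$O\big(2^{Cl}(\eps^{1/5}+\eps^{-C}\Lambda^{-1/2})\big),$$
with some $C\ge1$. We take $\eps=\Lambda^{-1/(4C)}$, $\delta=1/(40C)$ and $C_0\ge C/\delta$.
\end{proof}

\subsection{The singular integrals}

\begin{lemma}\label{singular}
We have $\|S_{j,l}\|_{L^1\to L^1}\lesssim1$ and $\|S_l\|_{L^1\to L^{1,\infty}}\lesssim1+l$. If $K_j$ is the kernel of $S_{j,l}$ and $D(y,\rho)=\{z\in\U:|z-y|<\rho\}$, then
\begin{equation}\label{tail}
\int_{M\setminus D(y,\rho)}|K_j(z,y)|\,\dd z\lesssim\frac{2^{l-j}}{\min(\rho,1)} .
\end{equation}
\end{lemma}

\begin{proof}
The operator $\Pi_j$ is convolution with a fixed Schwartz function, dilated to the scale $2^{-j}$. Horizontal curves of unit speed have bounded Euclidean speed in $\U$. So Lemma \ref{kernel} gives the first bound, \eqref{tail}, and
$$\|K_j(\cdot,y)-K_j(\cdot,y')\|_{L^1}\lesssim\min(1,2^j|y-y'|).$$
Let $|y-y'|\le\rho$. We use the last estimate when $2^j\rho\le2^l$, and \eqref{tail} otherwise. Since $j\ge l$,
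$$\sum_{j\ge j_l}\int_{M\setminus D(y,2\rho)}|K_j(z,y)-K_j(z,y')|\,\dd z\lesssim1+l .$$
The supports of the $\mu_p$ have bounded overlap, and so do those of the symbols of the $\Pi_j$. Hence
$$\|S_lu\|_{L^2}^2\lesssim\sum_j\|\Pi_ju\|_{L^2}^2\lesssim\|u\|_{L^2}^2 .$$
The Calder\'on--Zygmund decomposition in $\R^d$ now gives the weak type bound.
\end{proof}

\subsection{Proof of Theorem \ref{factorization}}

The operator $T$ is smoothing, because $m$ has compact support. We may therefore apply it term by term to sums of packets converging as compactly supported distributions. The errors in Proposition \ref{comparison} are summable over $\alpha$, $l\ge0$ and $j\ge j_l$. In view of \eqref{normA} and Lemma \ref{singular}, it remains to bound
$$\one_\Omega\,T\Big(B_\psi-\sum_{\alpha,l}\sum_{j\ge j_l}B_{j,l,\alpha}\Big)$$
on $L^1$.

The operator in parentheses has the form \eqref{defB}, with an amplitude $b(y,\omega,\lambda)$. For each $(y,\omega)$ with $r>0$, this amplitude is a symbol of order $0$ in $\lambda$, with uniform bounds, and it vanishes for $\lambda\ge Cr^{-C_0}$. We split it with the functions $\beta(2^{-j}\lambda)$, $j\ge0$.

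For each $j$, the directions with $r\le2^{j(-1/2+\eps_0)}$ contribute $O(2^{-j/8})$, by Proposition \ref{near}. A given direction lies in the complementary range, with a non-zero amplitude, for only $O(1+|\log r|)$ values of $j$. By Proposition \ref{direction}, \eqref{volume} and \eqref{fat}, these terms contribute at most
$$C\int_{\Sph}r^{-d/2}(1+|\log r|)\,\dd\omega\lesssim1 .\eqno\qed$$

\section{\textbf{The endpoint estimates}}\label{secproofs}

\subsection{Preliminary reductions}\label{reductions}

By complex conjugation it is enough to consider $m(t\sqrt L)e^{-it\sqrt L}$ with $t>0$. We replace $L$ by $t^2L$, so that the operator becomes $T$. This rescales the distance and leaves the constants of Lemma \ref{kernel} unchanged.

Let $F_0(s)=\beta_0(s)m(s)e^{-is}$. The difference $F_0-F_0(0)\beta_0$ is a sum of dyadic pieces at the scales $2^p\lesssim1$, of size $O(2^p)$. By Lemma \ref{kernel}, $F_0(\sqrt L)$ is bounded on $L^1$. So we may assume that $m=0$ on $[0,1]$. We may also assume that $m$ has compact support, since $m\,\beta_0(\cdot/R)$ is bounded in $S^{-\kappa}$ and the corresponding operators converge strongly on $L^2$.

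Finally we write
\begin{equation}\label{split}
m(|s|)e^{-i|s|}=F_1(s)+F_2(s),
\end{equation}
where $F_1$ and $F_2$ are even, $\hat F_1\in L^1$ is supported in $[-2,2]$, and $F_2$ is bounded in the Schwartz space. Then $F_2(\sqrt L)$ is bounded on $L^1$, and the kernel of $F_1(\sqrt L)$ is supported in $\{\dist\le2\}$.

\subsection{Proof of Theorem \ref{weak} for groups and for short times}

We use the charts of Lemma \ref{charts}, with $\psi=1$ and $\Omega=\U_1$. For $u$ supported in $\U_0$, Theorem \ref{factorization}, Lemma \ref{identity} and \eqref{split} give
\begin{equation}\label{final}
Tu=\one_\Omega\sum_{\alpha,l}S_{l,\alpha}A_{l,\alpha}u+E'u,\qquad\|E'\|_{L^1\to L^1}\lesssim1 .
\end{equation}
If the sum exceeds $s$ in modulus at some point, then one of its terms exceeds $c'2^{-l/4}s$ there, for a fixed $c'>0$. Since
$$\sum_l(1+l)\,2^{-l/2}\,2^{l/4}<\infty,$$
the weak type inequality holds for such $u$. It then also holds for $F_1(\sqrt L)u$.

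A general $u$ is a sum of functions $u_\nu$ with disjoint supports, contained in balls $B(y_\nu,c)$ whose centres are $c/2$-separated. By doubling, the supports of the $F_1(\sqrt L)u_\nu$ have bounded overlap. So the local inequalities add up.\qed

\medskip

If $m$ is supported in one dyadic interval, each $S_{l,\alpha}$ has $O(1)$ non-zero terms. In that case the same proof gives
\begin{equation}\label{dyadic}
\|T\|_{L^1\to L^1}\lesssim1 .
\end{equation}

\subsection{Proof of Theorem \ref{hardy}}

The space $H^1$ is invariant under left translations and dilations, and $T$ is continuous from $L^1$ to $L^{1,\infty}$. So it suffices to take $t=1$ and to bound $\|Ta\|_{L^1}$ for atoms $a$ centred at the identity \cite[Chapter 3]{FS}. In exponential coordinates $(x,x^*)\in\R^n\times\R^k$, such an atom of radius $\rho$ satisfies
$$\supp a\subset\{|x|\lesssim\rho,\ |x^*|\lesssim\rho^2\},\qquad\|a\|_\infty\lesssim\rho^{-n-2k},\qquad\int a=0 .$$
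If $\rho\gtrsim1$, the bound follows from \eqref{split} and the Cauchy--Schwarz inequality. So we assume that $\rho$ is small.

\emph{Low frequencies.} The convolution kernel of $\tilde\beta(\sqrt L)$ is a Schwartz function \cite{Hu}. The cancellation of $a$ gives $\|\tilde\beta(2^{-p}\sqrt L)a\|_{L^1}\lesssim2^p\rho$. By \eqref{dyadic}, the pieces $m\,\beta(2^{-p}\cdot)$ with $2^p\rho\le1$ contribute $O(1)$ in total.

We may thus assume that $m(s)=0$ for $s\le1/(2\rho)$. Then $S_{j,l}=0$ unless $2^{j}\rho\gtrsim2^l$. By \eqref{final}, it remains to sum the norms of the functions $S_{j,l}A_la$ in $L^1(\Omega)$. Each of them is $O(2^{-l/2})$.

\emph{High frequencies.} We use an exceptional set, as in \cite{SSS}. Let $\mathcal N_l$ be the Euclidean $C\rho$-neighbourhood of
$$\{Z(0,\omega):\ C^{-1}2^{-l}\le r(0,\omega)\le C2^{-l}\}.$$
By Theorem \ref{classical}(iii), $|\mathcal N_l|\lesssim2^{C'l}\rho$. Geodesics are invariant under left translations. So, for $C$ large, the $\rho$-neighbourhood of $\supp A_la$ lies in $\mathcal N_l$. By \eqref{tail},
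$$\|S_{j,l}A_la\|_{L^1(M\setminus\mathcal N_l)}\lesssim2^l(2^j\rho)^{-1}.$$

On $\mathcal N_l$ we return to $TB_{j,l}$. Integration by parts in $\zeta$ bounds the kernel of $B_{j,l}$ by $2^{C'l}2^{jd}\langle2^j(z-y)\rangle^{-2d}$. We apply Young's inequality from $L^2$ to $L^2$ in $x$, and from $L^1$ to $L^2$ in $x^*$:
$$\|B_{j,l}a\|_{L^2}\lesssim2^{C'l}\,2^{jk/2}\,\|a\|_{L^2_xL^1_{x^*}}\lesssim2^{C'l}\,2^{jk/2}\rho^{-n/2}.$$
This is where the shape of the atom enters. By \eqref{spectral},
$$\|TB_{j,l}a\|_{L^2}\lesssim2^{-(j-l)\kappa}\|B_{j,l}a\|_{L^2}+2^{-j}.$$
Since $\kappa-k/2=(n-1)/2$, Proposition \ref{comparison} and the Cauchy--Schwarz inequality give
$$\|S_{j,l}A_la\|_{L^1(\Omega\cap\mathcal N_l)}\lesssim2^{C''l}(2^j\rho)^{-(n-1)/2}+2^{-\delta j}.$$

Altogether, as $n\ge2$,
$$\|S_{j,l}A_la\|_{L^1(\Omega)}\lesssim\min\big(2^{-l/2},\,2^{C''l}(2^j\rho)^{-1/2}\big)+2^{-\delta j}.$$
The sum over the $j\ge j_l$ with $2^j\rho\gtrsim2^l$ is $O((1+l)2^{-l/2}+2^{-\delta j_l})$. This is summable in $l$.\qed

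\section{\textbf{Large times on a closed manifold}}\label{seclarge}

It remains to prove Theorem \ref{weak} when $M$ is closed and $t_0\le t\le t_1$. We make the reductions of section \ref{reductions}, and use a finite atlas that does not depend on $t$. Let $\phi_0\in C_c^\infty(\U_0)$ belong to a partition of unity, and take $\psi=\beta_0(r/r_1)$.

If $r_1$ is small, Theorem \ref{classical}(i) shows that the geodesics of length $2$ issued from $\supp\psi$ stay in $\U_1$. Theorem \ref{factorization} then applies with $\Omega=M$, and $TB_\psi\phi_0$ is of weak type $(1,1)$.

By Lemma \ref{identity}, we are left with $TB'$, where $B'=B_{1-\psi}\phi_0$ is a classical pseudodifferential operator of order $0$ microsupported away from $\Sigma$. The flow of $\sqrt H$, for times in $[-2,2]$, keeps its microsupport in a closed cone $\mathcal C$ disjoint from $\Sigma$. Choose a classical operator $Q$ of order $1$, elliptic on $\Sigma$ and microsupported outside $\mathcal C$. Then $P=L+Q^*Q$ is elliptic and non-negative.

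By propagation of singularities for $P$, the operator $(P-L)\cos(s\sqrt P)B'$ has a smooth kernel for $|s|\le2$. By Duhamel's formula,
$$\big(\cos(s\sqrt L)-\cos(s\sqrt P)\big)B'$$
is bounded from $L^1$ to $L^2$. Hence so is $(F_1(\sqrt L)-F_1(\sqrt P))B'$. The operators $F_2(\sqrt L)$ and $F_2(\sqrt P)$ are smoothing.

So $TB'$ differs from $m(\sqrt P)e^{-i\sqrt P}B'$ by an operator bounded on $L^1$. The latter is a Fourier integral operator of order $-(d-1)/2$ associated with a canonical graph \cite[Chapters 4 and 6]{So}. Such operators are of weak type $(1,1)$ by Tao's theorem \cite{Tao}. All bounds are uniform for $t$ in the compact interval $[t_0,t_1]$.\qed

\appendix
\section{}

We collect four standard facts, in the form used above.

\begin{lemma}\label{kernel}
If $F$ is an even Schwartz function, then for all $R>0$ and $y\in M$,
$$\int|F(\sqrt L/R)(z,y)|\,\big(1+R\dist(z,y)\big)\,\dd z\le C,$$
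where $C$ depends on finitely many seminorms of $F$.
\end{lemma}

\begin{proof}
Write $F=\sum_{p\ge0}F^p$, with $\hat F^p$ even and supported in $[-2^p,2^p]$, and $|F^p(s)|\lesssim2^{-pK}\langle s\rangle^{-K}$. The function $F^p(\sqrt L/R)\delta_y$ is supported in $B(y,2^p/R)$. By the heat kernel bound and doubling, its $L^2$ norm is $O(2^{-pK}|B(y,1/R)|^{-1/2})$ for $K$ large. We conclude by the Cauchy--Schwarz inequality and doubling.
\end{proof}

\begin{lemma}\label{identity}
The operator $B_\psi$ differs from the pseudodifferential operator with amplitude $\chi(z)\psi(y,\zeta/|\zeta|)(1-\beta_0(|\zeta|))$ by an operator with a smooth, uniformly bounded kernel. In particular $1-B_1$ maps $L^1(\U_0)$ to $L^2$.
\end{lemma}

\begin{proof}
The difference of the two amplitudes contains the factor
$$1-f_0\big(|\zeta|^{1/2}(z-y)\big)=|z-y|^{2N}|\zeta|^Nf_N\big(|\zeta|^{1/2}(z-y)\big),$$
where $f_N(x)=|x|^{-2N}(1-f_0(x))$ is a smooth symbol. Integration by parts turns $|z-y|^{2N}$ into $(-\Delta_\zeta)^N$, and the amplitude becomes $O(|\zeta|^{-N})$. Here $N$ is arbitrary.
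\end{proof}

\begin{lemma}\label{subelliptic}
We have $\|\chi u\|_{H^{1/2}}\lesssim\|(1+L)^{1/2}u\|_{L^2}$.
\end{lemma}

\begin{proof}
The fields $X_j$ and $[X_i,X_j]$ span the tangent space, with uniform bounds. For $v=\chi u$, the square of the left side is therefore bounded by $\|v\|^2+\sum\|X_jv\|^2$ and finitely many terms $|\langle X_iX_jv,Pv\rangle|$, with $P$ of order $0$. We move $X_i$ to the right and commute it with $P$. Each such term is then $O(\|X_jv\|(\|X_iv\|+\|v\|))$.
\end{proof}

\begin{lemma}\label{charts}
Consider the structure of $t^2L$, with $t>0$ arbitrary on a group, and $0<t\le t_0$ small on a closed manifold. After multiplying the measure by a constant, every $y_0\in M$ has a chart as in section \ref{coordinates}, with bounds independent of $t$ and $y_0$. Moreover $\U_0\supset B(y_0,c)$ for a fixed $c>0$, and the horizontal curves of length $3$ issued from $\U_0$ stay in $\U_1$.
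\end{lemma}

\begin{proof}
On a group, use dilations and left translations. On a closed manifold, take coordinates $(x,x^*)\in\R^n\times\R^k$ centred at $y_0$, with $X_j(y_0)=\partial_{x_j}$. They can be chosen with bounds uniform in $y_0$. Set $z=(x/t,x^*/t^2)$.

As $t\to0$, the fields $tX_j$ converge in $C^\infty_{\mathrm{loc}}$, uniformly in $y_0$, to fields $\partial_{x_j}+\ell_j(x)\cdot\partial_{x^*}$ with $\ell_j$ linear. The brackets of these fields are constant and reproduce those of the $X_j$ modulo $\mathcal D_{y_0}$, so the limit structure is fat. The normalized density tends to $1$. We take for $\U_0$ the unit ball, then $\U_1$ and $\U$ large, and finally $t_0$ small.
\end{proof}

\end{document}
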